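\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The Fukaya category determines the symplectic manifold]{The Fukaya category over the Novikov ring determines the symplectic manifold}
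\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic manifold of dimension at least four is determined up to symplectomorphism by its derived Fukaya category over the Novikov ring. The category may be generated by the real analytic branes in any non-empty countable set of Hamiltonian isotopy classes. In particular, it determines the Gromov--Witten invariants in all genera. This is a form of Kontsevich's conjecture that needs neither a generation hypothesis nor a splitting of the Hodge filtration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Homological mirror symmetry predicts that the Fukaya category of a closed symplectic manifold determines its Gromov--Witten invariants; see \cite{Kon} and \cite[Conjecture~2]{HH}. Costello proposed to prove this by comparing two open-closed field theories, one algebraic and one geometric \cite{Cos,CCT}. Hirschi and Hugtenburg \cite{HH} recently constructed the geometric one for an embedded Lagrangian. In genus zero the prediction has been established, under suitable assumptions, in the Calabi--Yau case \cite{GPS} and in the semisimple case \cite{AT}.

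These approaches work over the Novikov field $\Lambda$ and need two further inputs. The closed-open map has to be an isomorphism, and one has to choose a splitting of the non-commutative Hodge filtration. As noted in \cite[\S1.3]{HH}, for a general symplectic manifold it is not even known that the category is non-zero, and the splitting may be additional data.

Floer theory is naturally defined over the Novikov ring $\Lambda_0$, where displaceable Lagrangians survive as torsion objects \cite{FOOO,AFOOO,Fu21}. We show that over $\Lambda_0$ neither input is needed, because the category remembers the manifold.

\subsection{Main results}
Every symplectic manifold has a real analytic structure in which the symplectic form is analytic, unique up to symplectomorphism \cite{KL}. We fix one. A \emph{brane} is a closed connected embedded analytic Lagrangian with an orientation, a relative spin structure and a bounding cochain. A \emph{collection} $\bL$ consists of the branes in a non-empty countable set of Hamiltonian isotopy classes. Collections exist on every closed symplectic manifold of dimension at least four, by Lemma~\ref{lem:torus}. We write $\cD(X,\bL)$ for the $\mathbb Z/2$-graded triangulated category of twisted complexes on $\bL$, with coefficients in $\Lambda_0$. Precise definitions are in \S\ref{subsec:category}.

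\begin{intthm}\label{thm:main}
Let $(X,\omega)$ and $(X',\omega')$ be closed connected symplectic manifolds of dimension at least four, with collections $\bL$ and $\bL'$. If there is an exact $\Lambda_0$-linear equivalence
\[\Phi\colon \cD(X,\bL)\to\cD(X',\bL'),\]
then there is a symplectomorphism $X\to X'$. It carries the set of Lagrangians underlying $\bL$ onto the set of those underlying $\bL'$.
\end{intthm}

We do not assume that $\Phi$ takes branes to branes, or that it respects any Calabi--Yau structure. The last step of the proof is a rigidity theorem with no Floer theory in it. Graph moves, defined in \S\ref{subsec:analytic}, are the small exact analytic deformations of a Lagrangian.

\begin{intthm}\label{thm:extension}
Let $X$ and $X'$ be closed connected analytic symplectic manifolds of dimension at least four. Let $\cL$ and $\cL'$ be non-empty sets of closed connected embedded analytic Lagrangians in them, closed under graph moves. Suppose that an analytic symplectomorphism $\varphi\colon U\to U'$ between non-empty connected open subsets takes germs of members of $\cL$ to germs of members of $\cL'$, and that $\varphi^{-1}$ does the reverse. Then $\varphi$ extends to a symplectomorphism $X\to X'$ that carries $\cL$ onto $\cL'$.
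\end{intthm}

\subsection{Applications}
Gromov--Witten classes are invariant under symplectomorphisms \cite{HS}. Theorem~\ref{thm:main} therefore gives the following.

\begin{cor}
For every closed connected symplectic manifold of dimension at least four and every collection $\bL$, the category $\cD(X,\bL)$ determines the Gromov--Witten classes of $X$ in all genera and all degrees.
\end{cor}

Write $[L]$ for the collection given by the class of a single brane.

\begin{cor}
In dimension at least four, if $\cD(X,[L])\simeq\cD(X',[L'])$, then the pairs $(X,L)$ and $(X',L')$ are symplectomorphic.
\end{cor}

This applies even to a small torus in a Darboux ball, for which the category vanishes over $\Lambda$.

\begin{remark}
Theorem~\ref{thm:main} says nothing about the category over $\Lambda$, and it gives no formula for the Gromov--Witten invariants. We do not treat surfaces, uncountably many classes, or the idempotent completion of $\cD$.

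The restriction to analytic Lagrangians loses no Hamiltonian isotopy class, but the proof depends on it. Indeed, Theorem~\ref{thm:extension} is false for smooth Lagrangians. In a Darboux chart, take balls of radius $e^{-1/t}$ about the points $(t,t^{\alpha_2},\dots,t^{\alpha_{2n}})$, for a rapidly decreasing sequence of $t$ and distinct non-integers $\alpha_i>1$. A closed smooth Lagrangian meets only finitely many of these balls. So any infinite product of Hamiltonian diffeomorphisms supported in them preserves the set of smooth Lagrangians, although it need not be $C^1$.
\end{remark}

\subsection{Outline of the proof and related work}
Under a small Hamiltonian isotopy of a brane $K$, the length of the cokernel of the continuation map on $\Hom(K,E)$ records the values of the Hamiltonian at the points where $K$ meets $E$. These lengths are preserved by $\Phi$. Moving a brane $K\subset X$ and a brane $M\subset X'$ independently, we obtain from
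\[\Hom(K,\Phi^{-1}M)\cong\Hom(\Phi K,M)\]
a function that is analytic in $K$ for fixed $M$, and analytic in $M$ for fixed $K$. On an open set it is jointly analytic, and it is a generating function for a finite union of local conformal symplectomorphisms. Since $\Phi$ is invertible, there is exactly one of these and its conformal factor is $1$. This is the content of \S\ref{sec:local}. Theorem~\ref{thm:extension} is proved in \S\ref{sec:extension}.

Theorem~\ref{thm:main} is a symplectic analogue of reconstruction theorems such as that of Bondal and Orlov \cite{BO}. That categories over $\Lambda_0$ see the position of Lagrangians is known from Tamarkin's supports \cite{Tam} and from Fukaya's Gromov--Hausdorff distance \cite{Fu21}. Their $K$-theory was studied by Biran, Cornea and Zhang \cite{BCZ}. We know of no earlier result that recovers the manifold. Theorem~\ref{thm:extension} is modelled on the Cartan--Fubini extension theorem of Hwang and Mok \cite{HM}, with Lagrangians in place of rational curves. The results on separately analytic functions in Appendix~\ref{app} go back to Bernstein, Siciak and Bochnak \cite{Sic,BS}.

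\section{Fukaya categories over the Novikov ring}\label{sec:category}

\subsection{Analytic Lagrangians}\label{subsec:analytic}
From now on, Lagrangians are closed, connected, embedded and analytic, unless we speak of germs. Two Lagrangians with a common germ coincide.

A \emph{chart} at $K$ is an analytic symplectic identification of a neighbourhood of $K$ with a fibrewise convex neighbourhood of the zero section of $T^*K$. We regard functions on $K$ as functions on the chart, through the projection $\pi$. If $f$ is analytic and the graph $K_f$ of $df$ lies in the chart, we call the passage from $K$ to $K_f$ a \emph{graph move}.

A set of Lagrangians that is closed under graph moves is preserved by analytic Hamiltonian flows, as one sees by subdividing the time interval. Any Hamiltonian diffeomorphism can be $C^\infty$-approximated by such flows, with prescribed values at finitely many points. We use this without comment to put members of such a set in a required position.

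Embed $K$ analytically in the open unit cube of some $\bR^d$. Let $\cA(K)$ be the space of restrictions to $K$ of power series with absolutely summable coefficients, with the quotient norm. It is a separable Banach algebra of analytic functions. It contains the restrictions of all entire functions, and thus realises arbitrary jets at finitely many points. A map on an open subset of a Banach space is \emph{analytic} if it locally extends holomorphically to the complexification.

The \emph{velocity} of a family of Lagrangians in a given direction is the closed $1$-form obtained by contracting the normal variation with $\omega$. We normalise its sign so that the family $K_f$ has velocity $dg$ in the direction $g$.

We need the following facts on intersections.
\begin{itemize}
\item Call a finite-dimensional space $W$ of analytic functions on $K$ \emph{rich} if their differentials span every cotangent space. Then, by Sard's theorem, $K_{f+\xi}$ is transverse to a given submanifold for almost every small $\xi\in W$.
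\item In a family definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$, the number of isolated intersection points of two Lagrangians is bounded \cite{DM}. This includes compact finite-dimensional analytic families.
\item Consequently, for given $g$ and $L$ and for almost every small $\xi\in W$, the Lagrangian $K_{f+\xi+ug}$ is transverse to $L$ for all but finitely many $u$ in a given compact interval.
\end{itemize}

A set of Lagrangians is \emph{bounded} if its members are graphs of closed $1$-forms in a fixed compact part of a fixed chart, and these forms extend holomorphically, with a fixed bound, to a fixed complex neighbourhood of the base. The set of all Lagrangians is a countable union of bounded sets, because countably many charts suffice in the $C^1$ topology. This is the main use of analyticity.

A subset $S^*$ of an open set $S$ in a Banach space is \emph{large} if it is non-meagre in every non-empty open subset of $S$. By Baire's theorem, if a large set is divided into countably many parts, then one part is large in some smaller ball. We refer to this step as \emph{shrinking}.

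\subsection{The category}\label{subsec:category}
Let $\Lambda_0$ be the ring of series $\sum a_iT^{\lambda_i}$ with real coefficients, $\lambda_i\geq0$ and $\lambda_i\to\infty$. A module is \emph{almost zero} if it is killed by $T^\eta$ for every $\eta>0$. We work modulo almost zero modules throughout.

Fix a background class for the relative spin structures. If $K$ is a brane, then so is $K_f$, by transport along the linear isotopy.

\begin{definition}
A \emph{collection} is a non-empty set $\bL$ of branes that is closed under graph moves and has countably many \emph{classes} for the equivalence relation that they generate.
\end{definition}

Suppose that $K_{f_0}$ meets a Lagrangian germ transversally at $p$. For $f$ near $f_0$, the point $p$ moves to a point $p(f)$. Its \emph{action} is
\[a_p(f)=f(p(f))-\sigma(p(f)),\]
where $\sigma$ is a primitive of the Liouville form on the germ. It is analytic in $f\in\cA(K)$, and its derivative in the direction $g$ is $g(p(f))$.

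The following proposition collects all the Floer theory that we use in the proof of Theorem~\ref{thm:main}. The theorem holds for any model of the Fukaya category with these properties.

\begin{prop}\label{prop:floer}
The branes of $\bL$ are the objects of a $\mathbb Z/2$-graded $\Lambda_0$-linear $A_\infty$ category with the following properties.
\begin{enumerate}
\item[(F1)] If $K$ and $L$ are transverse, then $\hom(K,L)$ is almost quasi-isomorphic to the Floer complex, which is free on $K\cap L$. The parity $|p|$ of a point is given by its intersection sign, up to a factor that depends only on the dimension.
\item[(F2)] In every chart there are even classes $c_{f,f'}\in\Hom(K_f,K_{f'})$ for $f<f'$. They satisfy $c_{f',f''}c_{f,f'}=c_{f,f''}$. For constants $a$ we have $c_{f+a,f'+a}=c_{f,f'}$ and, if $a>0$, $c_{f,f+a}=T^a\,\mathrm{id}$.
\item[(F3)] Let $K_{f_0}$ be transverse to $L$. Then there are $\hbar>0$ and a $C^\infty$-neighbourhood of $f_0$ in which the following holds modulo $T^\hbar$. The Floer differentials vanish. Composition with $c_{f,f'}$, on $\hom(-,L)$ or on $\hom(L,-)$, is diagonal, and its entry at $p$ is a unit times $T^{a_p(f')-a_p(f)}$.
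\end{enumerate}
\end{prop}

\begin{proof}
We use the following standard results \cite{FOOO,Fu17,AFOOO}. A countable set of pairwise transverse branes forms an $A_\infty$ category over $\Lambda_0$. An isotopy generated by a positive Hamiltonian has a continuation class, and composing with it gives the usual continuation map. These classes are compatible with concatenation and invariant under homotopies that preserve the action. Adding a constant $a$ to the Hamiltonian multiplies the class by $T^a$. We choose the sign of the symplectic form on $T^*K$ so that increasing $f$ is the positive direction.

Non-transverse pairs are reached by a limit, as in \cite{Fu21}. To fix a model, choose a countable pairwise transverse subset $\bL_0$ that is $C^\infty$-dense in each class. For $K\in\bL$ choose $f_1<f_2<\cdots$ tending to $0$ with $K_{f_k}\in\bL_0$. Represent $K$ by the homotopy colimit of the Yoneda modules of the $K_{f_k}$. The map from $K_{f_k}$ to this colimit is invertible up to $T^{\eta_k}$, where $\eta_k\to0$. Hence the $\lim^1$ terms in the morphism groups are almost zero, and (F1) follows from the invariance of the Floer complex. Define $c_{f,f'}$ by factoring through some $T^\eta\colon K_g\to K_{g+\eta}$ with $K_g\in\bL_0$ and $f<g<g+\eta<f'$. The factor $T^\eta$ removes the $\lim^1$ ambiguity, and (F2) follows.

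For (F3), choose $2\hbar$ below the area of all non-constant holomorphic strips, discs and spheres for the pair $(K_{f_0},L)$. By Gromov compactness, if $f$ and $f'$ are close to $f_0$, then every continuation strip of energy less than $\hbar$ lies in the class of the thin strip from some $p(f')$ to $p(f)$. This class has energy $a_p(f')-a_p(f)$. Likewise the differential, which is odd, has no term of energy less than $\hbar$. So the map is diagonal, with entries divisible by the stated powers of $T$. By (F2), its composite with the map for $c_{f',f+\eta}$ is $T^\eta$ modulo $T^\hbar$. Hence the remaining factors are units.
\end{proof}

Let $\cD=\cD(X,\bL)$ be the cohomological category of twisted complexes, and write $\Hom^*=\Hom^0\oplus\Hom^1$. Every object $E$ is an iterated cone of finitely many shifted branes. We fix such a presentation and write $|E|$ for the union of the Lagrangians in it.

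We say that $K_f$ is \emph{generic} for $E$ if it is transverse to each of these Lagrangians and avoids the intersection of any two distinct ones. This is an open and dense condition on $f\in\cA(K)$.

\begin{lemma}\label{lem:torus}
Every closed symplectic manifold of dimension at least four contains a brane.
\end{lemma}

\begin{proof}
Let $L$ be the product torus with areas $(a,a,2a,\dots,2a)$ in an analytic Darboux ball, with $a$ small and the almost complex structure standard on the ball. By monotonicity, the discs of least area are the two standard regular families of area $a$.

Use the canonical model on $H^*(L;\Lambda_0)$ for a flat metric. Its only operation of energy zero is the cup product, and all other terms are divisible by $T^a$. By \cite{CO}, the coefficients of $T^a$ in $\fm_0$ and $\fm_1$ are, up to sign,
\[(\epsilon_1+\epsilon_2)\cdot1\qquad\text{and}\qquad\partial=\epsilon_1\iota_{\gamma_1}+\epsilon_2\iota_{\gamma_2}.\]
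Here $\gamma_1,\gamma_2$ are the boundaries of the two discs, and the signs $\epsilon_i$ can be prescribed by choosing the spin structure. Take $\epsilon_1=-\epsilon_2$. The operator $\partial$ is contraction with a non-zero vector, so it is acyclic.

Suppose that $b$ is odd of positive valuation and that $\sum_k\fm_k(b,\dots,b)$ has leading term $T^eo$ with $e>a$. This holds for $b=0$, unless the sum already vanishes. The cup product is graded commutative, so it contributes neither to this sum nor to the deformed differential $\fm_1^b$. Since $\fm_1^b$ kills the sum, we get $\partial o=0$. Write $o=\partial c$. Replacing $b$ by $b\mp T^{e-a}c$ removes the leading term. The exponents stay in a discrete set, so the process converges to a bounding cochain.
\end{proof}

\subsection{Lengths and cycles}
We recall some facts from \cite[\S2]{Sch}. Almost finitely generated $\Lambda_0$-modules are closed under kernels, cokernels and extensions. Each is approximated arbitrarily well by $\bigoplus\Lambda_0/T^{\gamma_i}$ for a unique sequence of \emph{elementary divisors} $\gamma_i\in[0,\infty]$, where $\infty$ denotes a free summand. A map that is invertible up to $T^\eta$ changes each divisor by at most $\eta$. The \emph{length} $\ell=\sum\gamma_i$ is additive in short exact sequences of torsion modules.

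The \emph{rank} of a module will mean its number of non-zero divisors. For an even map $u$ of $\mathbb Z/2$-graded modules, set
\[\ell^i(u)=\ell(\coker u^i)+\ell(\ker u^{i+1}),\qquad\ind(u)=\ell^0(u)-\ell^1(u).\]
The index is additive under composition and along long exact sequences. We write $c^*_{f,f'}$ for the map $\Hom^*(K_{f'},E)\to\Hom^*(K_f,E)$. Then $\ell^i(c^*_{f,f'})$ is the length of $\Hom^{i+1}(\Cone c_{f,f'},E)$.

\begin{lemma}\label{lem:rank}
All modules $\Hom^*(E,E')$ are almost finitely generated of finite rank. The divisors of $\Hom^*(K_f,E)$ are continuous in $f$ for the $C^0$ norm. Its rank is lower semicontinuous, and is bounded on compact finite-dimensional analytic families. Moreover, $\ell^i(c^*_{f,f'})$ is at most $\max(f'-f)$ times the sum of the ranks at $f$ and $f'$.
\end{lemma}

\begin{proof}
By (F2), $c_{f,f'}$ is invertible up to $T^\eta$ for every $\eta>\max(f'-f)$. This gives the continuity, the semicontinuity and the last claim. For a brane $L$, enlarge the family by a rich space. The members transverse to $L$ are then dense, and they meet $L$ in a bounded number of points. By (F1) and semicontinuity, this bounds the rank for all members. Long exact sequences give the general case.
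\end{proof}

A \emph{cycle} is a finite integer combination of oriented Lagrangians, where reversing the orientation changes the sign. If $K$ is transverse to a cycle $Z$, let $\langle K\cdot Z,g\rangle$ be the sum of the values $(-1)^{|p|}g(p)$ over the intersection points, counted with the multiplicities of $Z$. Let $z(E)$ be the signed sum of the branes in the presentation of $E$.

Since the index is additive under composition, there is a function $I_E$, unique up to a constant, with
\[I_E(f')-I_E(f)=\ind(c^*_{f,f'})\qquad\text{for }f<f'.\]

\begin{lemma}\label{lem:cycle}
The function $I_E$ is continuous on finite-dimensional analytic families. If $K_f$ is transverse to the branes in the presentation of $E$, then $I_E$ is analytic near $f$ and
\begin{equation}\label{eq:derivative}
dI_E(g)=\langle K_f\cdot z(E),g\rangle.
\end{equation}
Up to a constant, $I_E$ depends only on $z(E)$. The cycle $z(E)$ is independent of the presentation and defines a homomorphism on $K_0(\cD)$. The same statements hold with $\Hom^*(E,K_f)$ in place of $\Hom^*(K_f,E)$.
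\end{lemma}

\begin{proof}
Continuity follows from Lemma~\ref{lem:rank}. Let $E$ be a brane. By (F3), the chain map for $c_{f,f'}$ is injective, with cokernel $\bigoplus_p\Lambda_0/T^{a_p(f')-a_p(f)}$, and the induced differential on the cokernel is zero. This proves \eqref{eq:derivative} for branes, and additivity proves it in general.

Integrating \eqref{eq:derivative} along almost every line and using continuity shows that, for a brane $E$, the function $I_E$ depends only on the oriented Lagrangian. By additivity, $I_E$ depends only on $z(E)$. Conversely, \eqref{eq:derivative} recovers the multiplicity of a Lagrangian in $z(E)$ from any generic brane that crosses it.
\end{proof}

\subsection{Local multiplicities}
The index alone does not always distinguish $\omega$ from $-\omega$. We therefore need an unsigned version of \eqref{eq:derivative}.

\begin{prop}\label{prop:stalk}
Let $K_{f_0}$ be generic for $E$. Suppose that for all $f\in\cA(K)$ near $f_0$, the non-zero divisors of $\Hom^*(K_f,E)$ exceed some fixed $\delta>0$. Then there are integers $\mu_p^i\geq0$, for $p\in K_{f_0}\cap|E|$, such that
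\[\lim_{\epsilon\to0^+}\epsilon^{-1}\ell^i(c^*_{f,f+\epsilon g})=\sum_p\mu^i_p\,g(p(f))\]
for all $f$ near $f_0$ and all positive $g\in\cA(K)$. The same holds for $\Hom^*(E,K_f)$.
\end{prop}

\begin{proof}
For a $C^\infty$-small analytic function $e>0$, put $Q^i(e)=\Hom^{i+1}(\Cone c_{f,f+e},E)$. By (F1) and (F2), these modules have bounded rank, and their divisors are Lipschitz in $(f,e)$ for the $C^0$ norm. So the divisors extend by continuity to smooth functions $e\geq0$.

Suppose that the smooth function $e>0$ is constant near each $\pi(p(f))$, with value $t_p$. Choose bump functions $0\leq b_p\leq1$ with disjoint supports in these neighbourhoods, equal to $1$ near $\pi(p(f))$, and assume that the $t_pb_p$ are still $C^\infty$-small. We claim:
\begin{equation}\label{eq:split}
\text{the divisors of $Q^i(e)$ are those of }\textstyle\bigoplus_pQ^i(t_pb_p).
\end{equation}

Replace $e$ and $t_pb_p$ by analytic functions $e>e_p>0$ that approximate them to within $\eta$. The factorisations of $c_{f,f+e}$ through the $K_{f+e_p}$ give a morphism
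\[\bigoplus_p\Cone c_{f,f+e_p}\to\Cone c_{f,f+e}.\]
Let $R$ be its cone. Let $L$ be a brane in the presentation of $E$, and put $\bar L=\Cone(T^\hbar\colon L\to L)$. By (F3), the modules $\Hom^*(K_{f+e},\bar L)$ are free over $\Lambda_0/T^\hbar$, and the continuation maps between them are diagonal.

The module $\Hom^*(\Cone c_{f,f+e},\bar L)$ is an extension of the kernel of such a map by its cokernel. Both are sums over the points $q\in K_f\cap L$ of cyclic modules of length $t_q+O(\eta)$. For $e_p$ in place of $e$, the summand at $q\neq p$ has length $O(\eta)$. On the summands at $p$, the comparison maps have kernels and cokernels of length $O(\eta)$, because $a_p(f+e)-a_p(f+e_p)=O(\eta)$. Hence $\Hom^*(R,\bar L)$ has length $O(\eta)$.

Since $e$ is small, $\Hom^*(R,L)$ is killed by $T^\hbar$, and so it injects into $\Hom^*(R,\bar L)$. By long exact sequences, $\Hom^*(R,E)$ has length $O(\eta)$. Letting $\eta\to0$ proves \eqref{eq:split}.

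Now take $e$ to be a small constant $\epsilon<\delta$. Then $Q^*(\epsilon)$ is killed by $T^\epsilon$, and is an extension of the kernel of $T^\epsilon$ on $\Hom^*(K_f,E)$ by its cokernel. So all its non-zero divisors equal $\epsilon$. By \eqref{eq:split}, the same is true of $Q^i(\epsilon b_p)$. Let $\mu_p^i$ be their number. By continuity, $\mu^i_p$ is independent of $f$, of $\epsilon$ and of the bump function.

A second application of \eqref{eq:split} gives the formula for smooth $g>0$ that are constant near the points. The general case follows by $C^0$-approximation. For $\Hom^*(E,K_f)$, reverse the arrows.
\end{proof}

\section{A local symplectomorphism from an equivalence}\label{sec:local}

Let $\Phi$ be as in Theorem~\ref{thm:main}, and let $\cL$ and $\cL'$ be the sets of underlying Lagrangians. Throughout this section, $K\in\bL$ and $M\in\bL'$ are branes with charts. We let $f$ and $h$ range over open sets $S\subset\cA(K)$ and $S'\subset\cA(M)$, and write $g$ and $k$ for tangent directions to these sets.

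\subsection{Generating functions}
Consider the modules
\[H(f,h)=\Hom^*(K_f,\Phi^{-1}M_h)\cong\Hom^*(\Phi K_f,M_h).\]
Their rank is finite and lower semicontinuous, and hence locally constant on a dense open set. After shrinking $S$ and $S'$, we may assume that it is constant. We may also assume that all non-zero divisors exceed some $\delta>0$, and that $S$ and $S'$ have $C^0$-diameter much smaller than $\delta$.

The quantities $\ell^0$ and $\ell^1$ are then additive under composition of continuation maps. Indeed, let $u$ and $w$ be composable and invertible up to $T^\eta$, where $2\eta<\delta$. The kernel of $w$ is killed by $T^\eta$. It therefore consists of multiples of $T^\eta$, and so lies in the image of $u$. Thus the connecting map $\ker w\to\coker u$ vanishes.

Fix $f_-$ below $S$ and $h_+$ above $S'$, obtained from elements of these sets by adding small constants. Define
\[V^i(f,h)=\ell^i\bigl(H(f,h)\to H(f_-,h_+)\bigr),\qquad i=0,1.\]
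These functions are Lipschitz, and their increments in either variable are given by $\ell^i$ of the continuation maps. By Proposition~\ref{prop:stalk}, near an $f$ for which $K_f$ is generic for $\Phi^{-1}M_h$, we have
\begin{equation}\label{eq:slice}
V^i(\cdot,h)=\sum_p\mu^i_pa_p+\text{const}.
\end{equation}
Here we used that a continuous function is locally constant if its right derivative vanishes in every positive direction. The corresponding formula holds for $-V^i(f,\cdot)$, with a sum over the points of $M_h\cap|\Phi K_f|$.

\begin{prop}\label{prop:generating}
Let $V$ be $V^0$ or $V^1$. After shrinking $S$ and $S'$, the function $V$ is analytic and
\begin{equation}\label{eq:dV}
dV(g,k)=\sum_a\mu_a\,g(p_a)-\sum_b\mu'_b\,k(q_b).
\end{equation}
Here $\mu_a$ and $\mu'_b$ are positive integers, and the distinct points $p_a(f,h)\in K_f$ and $q_b(f,h)\in M_h$ depend analytically on $(f,h)$. For each $f$, the map $q_b(f,\cdot)$ is a submersion onto a Lagrangian germ. For each $b$, one of the following holds.
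\begin{enumerate}
\item We have $q_b^*\omega'=0$.
\item There is an index $a$ such that $p_a$ is locally an analytic function of $(f,q_b)$, and $\mu_a\,p_a^*\omega=\mu'_b\,q_b^*\omega'$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Analyticity.} For each $h$, formula \eqref{eq:slice} holds on some ball in $S$. We record the following data: a smaller such ball, a radius and a bound for the holomorphic extension of $V(\cdot,h)$, the non-zero multiplicities, and disjoint closed subsets of $K$ containing the projections of the corresponding points. All of these can be chosen from countable lists. After shrinking, they are the same for a dense set of $h$.

By continuity of $V$ and Montel's theorem, the holomorphic extension then exists for all $h$. Repeat the argument with the variables exchanged. Lemma~\ref{lem:bernstein}(1) shows that $V$ is analytic.

Formula \eqref{eq:dV} passes from the dense sets to all $(f,h)$ by compactness. Put $x_a=\pi(p_a)$ and $y_b=\pi(q_b)$. Finitely many of the functions $\sum\mu_ag(x_a)$ give local coordinates on the space of configurations $(x_a)$. So the $x_a$ are analytic, and likewise the $y_b$.

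For a dense set of $h$, the point $p_a(\cdot,h)$ is the intersection of $K_f$ with a fixed Lagrangian germ. Hence its derivative in the direction $g$ depends only on $dg(x_a)$, and has isotropic image. Both conditions are closed, so they hold for all $h$. The component of this derivative normal to $K_f$ is $dg(x_a)$ itself. Thus $p_a(\cdot,h)$ is a submersion onto a Lagrangian germ. In the same way, $q_b(f,\cdot)$ is a submersion onto a Lagrangian germ $N_b(f)$.

\emph{The basic identity.} Let $\theta$ be the Liouville form. Then $p_a^*\theta=d(f(x_a))-\alpha_a$, where $\alpha_a$ is the $1$-form $(g,k)\mapsto g(x_a)$. The same holds for $q_b$. Taking the exterior derivative of \eqref{eq:dV} gives
\begin{equation}\label{eq:identity}
\sum_a\mu_a\,p_a^*\omega=\sum_b\mu'_b\,q_b^*\omega'.
\end{equation}
Each of these forms vanishes on pairs of $f$-directions and on pairs of $h$-directions. On a pair $(g,k)$, the left side depends on $g$ only through the $dg(x_a)$, and the right side depends on $k$ only through the $dk(y_b)$. So their common value is
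\[\sum_{a,b}\beta_{ab}\bigl(dg(x_a),dk(y_b)\bigr)\]
for unique bilinear forms $\beta_{ab}$. The term $\mu_ap_a^*\omega$ is the sum of row $a$ of this block matrix, and the term $\mu'_bq_b^*\omega'$ is the sum of column $b$.

\emph{Splitting.} Fix $f$. The map $h\mapsto(q_b)_b$ is a submersion onto $\prod_bN_b(f)$. Since $p_a^*\omega(g,k)=\pm dg(\partial_kx_a)$, the points $x_a$ are locally functions on this product. Moreover, $\beta_{ab}\neq0$ exactly when the derivative of $x_a$ along the factor $N_b(f)$ is non-zero.

Contract \eqref{eq:identity} with a direction $g$. This shows that the differential of $\sum_a\mu_ag(x_a)$ is, up to sign, the sum over $b$ of $\mu_b'$ times the velocity of $N_b(f)$. The $b$-th term is a $1$-form on the factor $N_b(f)$. So the mixed second derivatives along two different factors vanish:
\[\sum_a\mu_a\Bigl(d^2g(\partial_bx_a,\partial_{b'}x_a)+dg(\partial_b\partial_{b'}x_a)\Bigr)=0\qquad(b\neq b').\]
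The $2$-jets of $g$ at the points $x_a$ are arbitrary. Therefore the symmetric product of $\partial_bx_a$ and $\partial_{b'}x_a$ vanishes, and one of these two vectors is zero.

So each row of $(\beta_{ab})$ has at most one non-zero block at each point. By symmetry, so does each column. As $S\times S'$ is connected and the blocks are analytic, all blocks but at most one in each row and each column vanish identically. If column $b$ is zero, we are in the first case. Otherwise we are in the second.
\end{proof}

\subsection{The motion of the cycle $z(\Phi K_f)$}
Let $\cK=\{(f,x):f\in S,\ x\in K_f\}$, and let $e\colon\cK\to X$ be the evaluation map. It is a submersion.

\begin{prop}\label{prop:motion}
After shrinking $S$, there are a large set $S^*\subset S$, non-zero integers $m_j$ and finitely many analytic families $(N_{j,f})_{f\in S}$ in $\cL'$ such that
\[z(\Phi K_f)=\sum_jm_jN_{j,f}\qquad\text{for }f\in S^*,\]
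where the Lagrangians on the right are distinct.

Each family is either constant or has the following property. Let $\cN_j$ be its total space and $e'\colon\cN_j\to X'$ the evaluation map. There are a constant $\kappa_j>0$ and an analytic map $\chi_j\colon\cN_j\to\cK$ over $S$ with
\begin{equation}\label{eq:conformal}
e'^*\omega'=\kappa_j\,\chi_j^*e^*\omega.
\end{equation}
In particular, its velocity in the direction $g$ is $\kappa_j\,d(g\circ\chi_j)$.
\end{prop}

\begin{proof}
After shrinking, there is a large set $S^*$ on which the number of Lagrangians in $z(\Phi K_f)$ and their multiplicities are constant, and the $j$-th one stays in a fixed bounded set. We treat one index $j$ at a time and omit it from the notation.

For each $f\in S^*$ there are a brane $M$ and a ball $S'\subset\cA(M)$ such that every $M_h$ with $h\in S'$ crosses $N_f$ transversally at a point on no other component of $z(\Phi K_f)$. Countably many pairs $(M,S')$ suffice, so we may assume that the pair is independent of $f$. Apply Proposition~\ref{prop:generating} to $V^0$ and to $V^1$.

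Let $f\in S^*$. By Lemma~\ref{lem:cycle}, for a dense set of $h$ the derivative of $V^0-V^1$ in the direction $k$ is $-\langle z(\Phi K_f)\cdot M_h,k\rangle$. So the crossing point is one of the points $q_b(f,h)$ for $V^0$ or for $V^1$. There are finitely many of these maps, so one of them takes values in $N_f$ on an open subset of $S'$. By analyticity it does so on all of $S'$. After shrinking again, it is the same map $q_b$ for all $f\in S^*$.

The germs $N_b(f)$ form an analytic family over $S$. For $f\in S^*$ they are pieces of the graphs $N_f$, which have bounded slope. So all of them are graphs, and Lemma~\ref{lem:bernstein}(2) extends $N_f$ to an analytic family over $S$.

If $q_b^*\omega'=0$, then the velocity of this family vanishes on an open set. Hence it vanishes everywhere, and the family is constant.

Otherwise, Proposition~\ref{prop:generating} defines $\chi$ on a neighbourhood of the section $f\mapsto q_b(f,h_0)$, for a fixed $h_0$, by $\chi(f,q_b)=(f,p_a)$. It satisfies \eqref{eq:conformal} with $\kappa=\mu_a/\mu'_b$. So the velocity of $N_f$ in the direction $g$ equals $\kappa\,d(g\circ\chi)$ there.

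Let $g$ run through the coordinates of the embedding $K\subset\bR^d$. The velocities are closed analytic forms on all of $N_f$. Integrating them continues $\pi\circ\chi$ to an analytic map from the universal cover of $\cN$ to $\bR^d$. By the identity theorem it takes values in $K$, so it is bounded. Deck transformations act on it by adding periods, so the periods vanish. Thus $\chi$ extends to $\cN$, and \eqref{eq:conformal} holds everywhere.

The velocities are exact, so all the $N_f$ are related by graph moves. Hence they lie in $\cL'$.
\end{proof}

\subsection{The transfer formula}

\begin{theorem}\label{thm:transfer}
The manifolds $X$ and $X'$ have the same dimension. Every non-empty open subset of $X$ contains a non-empty connected open set $U$ with an analytic symplectic embedding $\varphi\colon U\to X'$ and a sign $m$ such that
\[z(\Phi^{-1}M)|_U-m\,\varphi^*M\]
depends only on the class of $M\in\bL'$.

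Moreover, there are $K$, $S$ and a large set $S^*\subset S$ with the following two properties. The $K_f$ with $f\in S$ cover $U$. For $f\in S^*$, the set $\varphi(K_f\cap U)$ lies in the support of $z(\Phi K_f)$.
\end{theorem}

\begin{proof}
By symmetry we may assume that $\dim X'\leq\dim X$, as the proof will show that the dimensions are equal. Choose $K$ through the given open set. Apply Proposition~\ref{prop:motion} with $S$ close to $0$.

\emph{Step 1: the local maps.} Fix $f_0\in S$. By Sard's theorem, some point $x_0\in K_{f_0}$ in the given open set is a regular value of all the maps $\chi_j\colon N_{j,f_0}\to K_{f_0}$. It has finitely many preimages, which we number $1,\dots,r$. If $\dim X'<\dim X$, then $r=0$.

Near the $i$-th preimage, the corresponding map $\chi_j$ is a local diffeomorphism. By \eqref{eq:conformal}, the map $e'\circ\chi_j^{-1}$ pulls $\omega'$ back to $\kappa_je^*\omega$, which has rank $\dim X'$. So it is a submersion whose differential has the same kernel as that of $e$. It therefore factors as $\varphi_i\circ e$, where $\varphi_i$ is analytic and defined near $x_0$.

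We re-index the constants by $i$, so that $\varphi_i^*\omega'=\kappa_i\omega$. We choose the sign of $m_i$ so that it is the multiplicity of the oriented germ $\varphi_i(K_f)$ in $z(\Phi K_f)$ for $f\in S^*$.

Shrink $S$ and choose a small connected neighbourhood $U$ of $x_0$ that is covered by the $K_f$. We may assume that for all $f\in S$ and $x\in K_f\cap U$, the preimages of $x$ under the $\chi_j$ are exactly the points $\varphi_i(x)$, each on its own family. The maps $\varphi_i$ are distinct, because the $N_{j,f}$ are distinct for $f\in S^*$.

\emph{Step 2: the formula.} We claim that for $M_0$ and $M_1$ in the same class,
\begin{equation}\label{eq:transfer}
\bigl(z(\Phi^{-1}M_0)-z(\Phi^{-1}M_1)\bigr)\big|_U=\sum_{i=1}^r\kappa_im_i\,\varphi_i^*(M_0-M_1).
\end{equation}
It suffices to treat a graph move. Adding a constant to the function, we may assume that there is a continuation class $M_0\to M_1$. Put $E_\nu=\Phi^{-1}M_\nu$ for $\nu=0,1$.

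For an object $A$ of $\cD(X',\bL')$, let $J(A)$ be the index of $\Hom^*(A,M_0)\to\Hom^*(A,M_1)$. By Lemma~\ref{lem:cycle}, $J$ is additive and depends only on $z(A)$. Continuation maps in the two variables commute. Hence, up to constants,
\begin{equation}\label{eq:J}
J(\Phi K_f)=I_{E_0}(f)-I_{E_1}(f),\qquad J(N_F)=I_{M_0}(F)-I_{M_1}(F),
\end{equation}
where $N_F$ denotes the graphs in any chart at a brane of $\bL'$. For $f\in S^*$ we have
\begin{equation}\label{eq:Jsum}
J(\Phi K_f)=\sum_jm_jJ(N_{j,f}).
\end{equation}
By Lemma~\ref{lem:rank}, both sides are continuous wherever the relevant ranks are locally bounded, which is on a dense open set. So \eqref{eq:Jsum} holds on a dense open subset of $S$.

Suppose that \eqref{eq:transfer} fails. The difference of its two sides is a finite real combination of closed analytic submanifolds of $U$. Choose an open piece of one of them on which the multiplicity is non-zero, and near which the union of all these submanifolds is smooth. Choose $f$ such that \eqref{eq:Jsum} holds near $f$, such that $K_f$ is generic for $E_0$ and $E_1$, and such that $K_f$ meets this piece transversally at a point $x$.

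We differentiate \eqref{eq:Jsum} in the direction of the Gaussian
\[g_\tau(y)=\exp\bigl(-\tau|y-\pi(x)|^2\bigr),\qquad y\in K\subset\bR^d,\]
and let $\tau\to\infty$. By \eqref{eq:derivative} and \eqref{eq:J}, the derivative of the left side tends to the local intersection number of $K_f$ with $z(E_0)-z(E_1)$ at $x$.

On the right side the constant families contribute nothing. For the others, write $N_{j,f}=N_F$ in a chart and put $G=\kappa_j\,g_\tau\circ\chi_j$. Then $N_{j,f+\epsilon g_\tau}$ is the graph for a function $F+\epsilon G+O(\epsilon^2)$. By Lemma~\ref{lem:rank}, the error changes $J$ by $O(\epsilon^2)$. For almost every small $\xi$ in a fixed rich space, Lemma~\ref{lem:cycle} and \eqref{eq:J} give
\[J(N_{F+\xi+\epsilon G})-J(N_{F+\xi})=\int_0^\epsilon\bigl\langle N_{F+\xi+uG}\cdot(M_0-M_1),G\bigr\rangle\,du.\]
This family is definable in $\bR_{\mathrm{an},\exp}$. So the number of intersection points in the integrand is bounded independently of $\xi$, $u$ and $\tau$.

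Near the points $\varphi_i(x)$ the intersections are transverse, by the choice of $x$, and $G(\varphi_i(x))=\kappa_i$. Outside fixed neighbourhoods of these points, $G$ tends to $0$ uniformly as $\tau\to\infty$. Now let $\xi\to0$, divide by $\epsilon$, let $\epsilon\to0$, and finally let $\tau\to\infty$. The maps $\varphi_i$ preserve orientations. So the derivative of the right side of \eqref{eq:Jsum} tends to the local intersection number at $x$ of $K_f$ with the right side of \eqref{eq:transfer}. This contradicts the choice of $x$, and \eqref{eq:transfer} follows.

\emph{Step 3: there is exactly one local map.} Choose $x\in U$ for which the points $\varphi_i(x)$ are distinct. Choose $M_0$ through exactly one of them, and $M_1$ in the same class through none. Then \eqref{eq:transfer} shows that each $\kappa_im_i$ is an integer.

By \eqref{eq:transfer}, the local cycle
\[z(\Phi^{-1}M)|_U-\sum_i\kappa_im_i\,\varphi_i^*M\]
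depends only on the class of $M$. There are countably many classes, so these local cycles generate a countable group $\Gamma$. Summing over a presentation of $\Phi K_f$ gives
\[K_f|_U=z(\Phi^{-1}\Phi K_f)|_U\in\sum_i\kappa_im_i\,\varphi_i^*z(\Phi K_f)+\Gamma.\]
Modulo constants, $f$ is determined by any germ of $K_f$. So $K_f$ shares a germ with an element of $\Gamma$ for only countably many $f$ modulo constants. Choose any other $f\in S^*$ with $K_f\cap U\neq\emptyset$. Comparing the multiplicities of a germ of $K_f$ on the two sides gives
\[1=\sum_{i=1}^r\kappa_im_i^2.\]
Each term is the product of the two non-zero integers $\kappa_im_i$ and $m_i$, and it is positive because $\kappa_i>0$. Hence $r=1$, $m_1=\pm1$ and $\kappa_1=1$. In particular the dimensions agree, and we take $\varphi=\varphi_1$ and $m=m_1$.
\end{proof}

\begin{cor}\label{cor:local}
There is an analytic symplectomorphism $\varphi\colon U\to U'$ that satisfies the hypothesis of Theorem~\ref{thm:extension} for $\cL$ and $\cL'$.
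\end{cor}

\begin{proof}
Take $\varphi$ from Theorem~\ref{thm:transfer}. Let $M\in\bL'$ pass through $\varphi(x)$, and choose $M_0$ in the same class that avoids this point. The germ of $\varphi^{-1}(M)$ at $x$ occurs in $z(\Phi^{-1}M)-z(\Phi^{-1}M_0)$. So it is the germ of a member of $\cL$.

Now apply Theorem~\ref{thm:transfer} to $\Phi^{-1}$ and the open set $\varphi(U)$. We obtain $U'\subset\varphi(U)$ and $\psi\colon U'\to X$. As above, $\psi^{-1}$ takes germs of members of $\cL$ to germs of members of $\cL'$. It remains to show that $\psi=\varphi^{-1}$.

We have $z(\Phi K_f)|_{U'}=\pm\psi^*K_f+Z$ for a fixed local cycle $Z$. For $f\in S^*$, the left side contains $\varphi(K_f\cap U)\cap U'$. Apart from countably many $f$ modulo constants, no germ of this set occurs in $Z$. So $\psi\varphi$ maps $K_f\cap\varphi^{-1}(U')$ into $K_f$ for a dense set of $f\in S$, and by continuity for all $f\in S$. The $K_f$ through a given point have no other point in common. Hence $\psi\varphi$ is the identity, and we replace $U$ by $\varphi^{-1}(U')$.
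\end{proof}

\section{Extending local symplectomorphisms}\label{sec:extension}

In this section we prove Theorem~\ref{thm:extension}. Let $2n\geq4$ be the common dimension. Its hypotheses are symmetric in $X$ and $X'$, and we use each lemma in both directions.

If $L\in\cL$ and $o\in L\cap U$, then a unique $L'\in\cL'$ contains the germ of $\varphi(L)$ at $\varphi(o)$. We call it the \emph{partner} of $L$ at $o$.

For a subset $Z\subset L$, let $\fa_Z\subset\cA(L)$ be the closed ideal of functions that vanish on $Z$ together with their differentials. Thus $Z\subset L_f$ for $f\in\fa_Z$.

\subsection{Extension along a Lagrangian}

\begin{lemma}\label{lem:along}
Suppose that $o\in Z$ and $\fa_Z\neq0$. Every neighbourhood of $0$ in $\fa_Z$ contains a ball $S$ on which the partners $L'_f$ of $L_f$ at $o$ form an analytic family. For $f\in S$, the germ of $\varphi^{-1}|_{L'_f}$ at $\varphi(o)$ extends to an analytic map $\chi_f\colon L'_f\to L_f$. These maps depend analytically on $f$ along finite-dimensional affine subspaces.
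\end{lemma}

\begin{proof}
After shrinking, the partners lie in a bounded set for a dense set of $f\in S$. Near $\varphi(o)$ they are the germs $\varphi(L_f)$, which depend analytically on $f$. These germs have bounded slope on a dense set, so all of them are graphs. Lemma~\ref{lem:bernstein}(2) extends them to an analytic family of closed Lagrangians. By the identity theorem, its members are the partners.

The velocity of $L'_f$ in the direction $g\in\fa_Z$ is a closed analytic $1$-form, equal to $d(g\circ\varphi^{-1})$ near $\varphi(o)$. Restrict $f$ to a finite-dimensional ball, and let $\cN$ be the total space of the family over it. Then, for every $g\in\fa_Z$, the function $g\circ\varphi^{-1}$ continues analytically to the universal cover of $\cN$.

Fix a non-zero $g_0\in\fa_Z$, and let $x$ be one of the coordinates of the embedding $L\subset\bR^d$. Let $u_j$ be the continuation of $(g_0x^j)\circ\varphi^{-1}$. Then $u_0$ is not identically zero, and
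\[u_j\,u_0^{\,j-1}=u_1^{\,j}\qquad\text{for all }j\geq1.\]
Rings of convergent power series are unique factorisation domains. So $u_0$ divides $u_1$ at every point, and $x\circ\varphi^{-1}=u_1/u_0$ continues analytically as well.

These continuations define a map from the universal cover to $\bR^d$. It takes values in $L$, by the identity theorem. Hence each $u_j$ is bounded and therefore has no periods. So the map descends to $\cN$. Composing it with the section $df$ gives $\chi_f$.
\end{proof}

\begin{lemma}\label{lem:diffeo}
Let $L'$ be the partner of $L$ at $o$. If the germ of $\varphi|_L$ at $o$ extends to an analytic map $\psi\colon L\to L'$, then $\psi$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Since $n\geq2$, there is an embedded analytic circle $\gamma\subset L$ through $o$ that contains two given points, or is tangent to a given vector. By Cartan's theorem \cite{Car}, some non-zero analytic function on $L$ vanishes on $\gamma$. Include it among the coordinates that define $\cA(L)$. Its square lies in $\fa_\gamma$.

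Lemma~\ref{lem:along} gives $L_f\supset\gamma$ and an analytic map $\chi_f\colon L'_f\to L_f$. Near $o$, we have $\psi(\gamma)\subset L'_f$ and $\chi_f\circ\psi=\mathrm{id}$ on $\gamma$. By the identity theorem, both statements hold on all of $\gamma$.

Hence $\psi$ separates the two points, or does not kill the vector. As these were arbitrary, $\psi$ is an embedding. It is onto because $L'$ is connected.
\end{proof}

Applied to $\varphi^{-1}$, this shows that the maps $\chi_f$ of Lemma~\ref{lem:along} are diffeomorphisms.

\begin{prop}\label{prop:neighbourhood}
Let $Z\subset L$ be a finite set containing $o$. There are arbitrarily small $f\in\fa_Z$ such that the germ of $\varphi$ at $o$ extends to an analytic symplectic map on a neighbourhood of $L_f$, which is injective on $L_f$.
\end{prop}

\begin{proof}
Take $f$ in the ball $S$ of Lemma~\ref{lem:along}, and translate the chart so that $L_f$ becomes the zero section. Choose a finite-dimensional subspace $W\subset\fa_Z$ whose differentials span the cotangent space at each point outside $Z$, and whose Hessians realise all quadratic forms at each point of $Z$. For $s$ in a small ball of $W$ and $x\in L$, put
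\[e(s,x)=(x,ds(x)),\qquad\Psi(s,x)=\chi_{f+s}^{-1}\bigl(e(s,x)\bigr)\in X'.\]
Near $(0,o)$ we have $\Psi=\varphi\circ e$. So $\Psi^*\omega'=e^*\omega$ everywhere.

For $x\notin Z$ the map $e$ is a submersion, so this form has rank $2n$. It follows that $d\Psi$ and $de$ have the same kernel. The fibres of $e$ are convex. Hence $\Psi$ descends to an analytic symplectic map on a neighbourhood of $L_f\setminus Z$.

Near a point of $Z$, choose coordinates $(x,\xi)$ on $T^*L$ centred at that point, and complexify. We have $ds(x)=\mathrm{Hess}(s)\,x+O(|x|^2)$. So $e$ is a submersion for all small complex $x\neq0$, and its image contains a set
\[\Omega=\{0<|x|<\rho,\ |\xi|<c|x|\}\subset\mathbb C^{2n}.\]
By the same argument as before, $\Psi$ descends to a holomorphic map on $\Omega$. We may assume that it takes values in a coordinate chart.

The set $\Omega$ contains the product of a spherical shell in $x$ with a ball in $\xi$. Since $n\geq2$, Hartogs' theorem extends the map to a neighbourhood of the origin. The extension is real and symplectic, by the identity theorem.

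These germs agree along $L_f$, so they define a map on a neighbourhood of $L_f$. Its restriction to $L_f$ is $\chi_f^{-1}$, which is injective.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Consider the \'etal\'e space of germs of analytic symplectomorphisms from $X$ to $X'$. Let $Y$ be its connected component containing the germs of $\varphi$. The source and target maps
\[\sigma\colon Y\to X,\qquad\sigma'\colon Y\to X'\]
are local symplectomorphisms. We show that both are bijective.

Let $x\in X$. Some member of $\cL$ passes through $x$ and a point $o\in U$. Proposition~\ref{prop:neighbourhood}, with $Z=\{o,x\}$, shows that $x\in\sigma(Y)$. So $\sigma$ is surjective.

Suppose that $\sigma'(y_1)=\sigma'(y_2)$ with $y_1\neq y_2$. Distinct analytic germs differ at nearby points. After moving $y_1$ and $y_2$ slightly, we may therefore assume that $\sigma(y_1)\neq\sigma(y_2)$. Choose a path in $Y$ from $y_1$ to $y_2$ that passes through the germ of $\varphi$ at some $o\in U$. After a perturbation, it projects to an embedded arc in $X$.

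Any two embedded arcs in $X$ are Hamiltonian isotopic. So some $L\in\cL$ contains a $C^0$-close arc with the same endpoints that passes through $o$. Apply Proposition~\ref{prop:neighbourhood} with $Z=\{o,\sigma(y_1),\sigma(y_2)\}$. The resulting $L_f$ still contains such an arc. Continuing $\varphi$ from $o$ along this arc gives the germs $y_1$ and $y_2$ at its ends. The extension is injective on $L_f$, which contradicts $\sigma'(y_1)=\sigma'(y_2)$. So $\sigma'$ is injective.

By symmetry, $\sigma'$ is surjective and $\sigma$ is injective. Thus $\sigma'\circ\sigma^{-1}$ is a symplectomorphism that extends $\varphi$.

This symplectomorphism takes each member of $\cL$ that meets $U$ to its partner. Every member of $\cL$ can be moved to meet $U$ by an analytic Hamiltonian flow, and the symplectomorphism conjugates such flows. Hence it carries $\cL$ into $\cL'$, and by symmetry onto $\cL'$.
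\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Corollary~\ref{cor:local} with Theorem~\ref{thm:extension}.
\end{proof}

\appendix
\section{Separately analytic functions}\label{app}

The following lemma is a form of the theorems of Bernstein and Siciak \cite{Sic,BS}. We include the short proof.

\begin{lemma}\label{lem:bernstein}
Let $S$ and $S'$ be open subsets of real Banach spaces.
\begin{enumerate}
\item Let $F\colon S\times S'\to\bR$ be continuous. Suppose that there are $\rho,C>0$ such that each $F(\cdot,s')$ and each $F(s,\cdot)$ extends holomorphically, with bound $C$, to the complex ball of radius $\rho$ about every point. Then $F$ is analytic.
\item Let $Y$ be a compact connected analytic manifold, $G$ a connected complex neighbourhood of it, and $Y_0\subset Y$ a non-empty open set. Let $F\colon S\times Y_0\to\bR$ be analytic. Suppose that for a dense set of $s$, the function $F(s,\cdot)$ extends holomorphically to $G$ with a fixed bound $C$. Then $F$ extends to an analytic function on $S\times Y$.
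\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2). By the theorems of Montel and Vitali, every $F(s,\cdot)$ extends to $G$ with bound $C$, and the extension is continuous in $s$.

Restrict $s$ to a small cube in an affine subspace of dimension $d$, and expand in Chebyshev polynomials:
\[F(s,y)=\sum_\nu a_\nu(y)\,T_\nu(s).\]
The coefficients are holomorphic on $G$ and bounded by $2^dC$. On a small closed ball in $Y_0$, they are $O(\vartheta^{|\nu|})$ for some $\vartheta<1$, because $F$ is analytic there. By the two-constants theorem, they are $O(\vartheta^{c|\nu|})$ on a smaller complex neighbourhood of $Y$, for some $c>0$. So the series converges on a complex neighbourhood of the product of the cube with $Y$.

Thus $F$ is analytic along all finite-dimensional subspaces, and its homogeneous Taylor terms in $s$ are polynomials. For $d=1$, the estimates are uniform in the unit vector that spans the line. Hence the Taylor series converges in norm, and $F$ is analytic.

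For (1), apply the same argument with $y$ in a cube in a finite-dimensional subspace of the second Banach space. The estimates are uniform on products of two lines.
\end{proof}

We apply (2) to $1$-forms by embedding the cotangent bundle in a trivial bundle.

\end{document}
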